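\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\def\d{\partial}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}

\title[Aspherical link complements]{Aspherical link complements, branched covers and homology of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe a hyperbolization procedure that changes a manifold only by removing a submanifold of codimension two. There are three main results.

(I) Every closed PL manifold contains a codimension two submanifold with trivial normal bundle whose exterior is nonpositively curved, hence aspherical, and has incompressible boundary.

(II) Every closed connected PL manifold of dimension $n\ge2$ is the quotient of a closed nonpositively curved manifold by an isometric involution. In particular, it is the quotient of $\R^n$ by a properly discontinuous group action.

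(III) Every closed PL manifold of dimension $2m\ge4$ receives a degree one map from a closed nonpositively curved manifold that is an isomorphism on homology, with arbitrary local coefficients, in all degrees other than $m$.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolization procedure turns a closed triangulated manifold $M$ into a closed aspherical manifold that maps onto $M$ (see Gromov~\cite{Gro}, Davis and Januszkiewicz~\cite{DJ}, and Charney and Davis~\cite{CD}). There are also relative procedures~\cite{DJW}, and Belegradek~\cite{Bel} used one of them to build aspherical manifolds with prescribed retracts. These constructions replace each simplex by something topologically complicated, so the output is far from $M$. In dimension three one can do much better: by a theorem of Myers~\cite{Mye}, every closed orientable $3$--manifold becomes hyperbolic once a suitable knot is removed. We show that, for nonpositive curvature, removing a submanifold of codimension two is enough in every dimension.

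A \emph{link} in a PL $n$--manifold $M$ is a closed PL $(n{-}2)$--manifold $Z$ together with a PL embedding of $Z\times D^2$ in the interior of $M$. Its \emph{exterior} is the complement of $Z\times\mathrm{Int}\,D^2$.

\begin{thm}\label{thm:link}
Every closed PL manifold of dimension $n\ge2$ contains a link whose exterior has a piecewise Euclidean, locally $CAT(0)$ metric with locally convex boundary. In particular, the link and its exterior are aspherical, and the boundary of the exterior is incompressible.
\end{thm}

If $M$ is smooth, the link can be smoothed by a theorem of Wall~\cite{Wal}. Theorem~\ref{thm:link} is a special case of Theorem~\ref{thm:main}, which applies to any finite simplicial complex. Section~\ref{sec:rel} gives a relative version for manifolds with boundary.

As far as I know, above dimension three such links had been found only in special manifolds. The best known one is Ivan\v{s}i\'c's link of five tori in $S^4$ with hyperbolic complement~\cite{Iva}. By contrast, for $n\ge4$ a knotted sphere in $S^n$ can have aspherical complement only if its group is $\Z$ (see Dyer and Vasquez~\cite{DV}).

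\begin{cor}\label{cor:cover}
Let $M$ be a closed connected PL manifold of dimension $n\ge2$, and let $k\ge2$. Then $M$ has a $k$--fold cyclic cover $N$, branched along a link, that carries an invariant locally $CAT(0)$ metric. Consequently $M$ is homeomorphic to $\R^n/\Gamma$, where $\Gamma$ is a group acting properly discontinuously on $\R^n$ by isometries of a $CAT(0)$ metric.
\end{cor}

Gromov asked whether every closed smooth manifold is the quotient of hyperbolic space by a discrete group of isometries (see Panov and Petrunin~\cite{PP}). The corollary answers the $CAT(0)$ version of this question. It says nothing about constant curvature, since our metrics are singular and contain flats. The closest earlier results I know are due to Leary and Nucinkis~\cite{LN} and Leary~\cite{Lea}. In particular, \cite{Lea} shows that every simplicial complex is \emph{homotopy equivalent} to the quotient of a locally $CAT(0)$ complex by an involution.

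Kan and Thurston~\cite{KT} proved that every connected complex has the homology of an aspherical one. For closed manifolds of even dimension the analogous statement runs into the Euler characteristic. It fails for $S^2$. It also fails for $(S^1{\times}S^3)\#(S^1{\times}S^3)$, according to the recent preprint~\cite{OAI} on the four-dimensional Singer conjecture. By refilling the link of Theorem~\ref{thm:link} we confine the failure to a single degree.

\begin{thm}\label{thm:homology}
Let $M$ be a closed connected PL manifold of dimension $2m\ge4$. There is a closed, locally $CAT(0)$ PL $2m$--manifold $N$ and a degree one map $f\colon N\to M$ such that
\[
f_*\colon H_i(N;f^*\cL)\to H_i(M;\cL)
\]
is an isomorphism for all $i\ne m$ and all local coefficient systems $\cL$ on $M$.
\end{thm}

The classical procedures give only surjectivity on homology. Taking $M=S^{2m}$ we get closed aspherical $2m$--manifolds with no integral homology in degrees $0<i<m$. For $m=2$ such examples are due to Ratcliffe and Tschantz~\cite{RT}, following rational ones of Luo~\cite{Luo}.

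The proof of Theorem~\ref{thm:link} follows the inductive scheme of Gromov's cylinder construction~\cite{Gro,DJ}. The boundary of a simplex is the double of a hemisphere. We fill it with the product of that hemisphere and an interval, and make the boundary convex by drilling out a parallel copy of the equator. This copy crosses the submanifolds drilled out earlier. The main point is a four-dimensional block that resolves the crossings while keeping both the topology and the curvature condition. It is made by torus surgeries on products of surfaces, a familiar device in dimension four (see eg~\cite{FPS}). For Theorem~\ref{thm:homology} we simplify the link by repeatedly replacing a component with a chain of doubles of its pieces. This step adapts the necklace constructions of Blankinship~\cite{Bla} and of Daverman and Edwards~\cite{DE}.

\section{Nonpositively curved polyhedra}\label{sec:npc}

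Our reference is Bridson and Haefliger~\cite{BH}. A \emph{space} is a compact polyhedron, possibly empty or disconnected, with a piecewise Euclidean length metric. Manifolds are compact and PL, and \emph{NPC} means locally $CAT(0)$. A \emph{local isometry} is a PL map that preserves distances near each point, and a subspace is \emph{convex} if its inclusion is a local isometry. NPC spaces are aspherical and their convex subspaces are incompressible, ie $\pi_1$--injective. Both terms refer to each component.

Products of NPC spaces are NPC, and the fixed set of an isometric involution of an NPC space is convex. A planar region bounded by a polygonal curve with all interior angles $\ge\pi$ is NPC with convex boundary. We call an angle $3\pi/2$ a \emph{reflex corner}.

Let $U$ and $V$ be NPC, let $H\subset V$ be convex, and let $\phi\colon H\to U$ be a local isometry. Then $U\cup_\phi V$ is NPC, $U$ is convex in it, and $V$ maps to it by a local isometry. This follows by applying~\cite[II.11.1]{BH} finitely many times near each point. We call such a description of a space a \emph{splitting}. The NPC spaces below are built by gluings of this kind.

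Conversely, let $V\to X$ be a local isometry of NPC spaces and let $H\subset V$ be convex. Suppose $V\setminus H$ maps homeomorphically onto an open set that misses the image of $H$. Then the complement $U$ of this open set is convex, because a short geodesic leaving $U$ and returning to it would contradict the convexity of $H$. So we get a splitting $X=U\cup_\phi V$.

Throughout, $S=\R/4\Z$, and we identify $S$ with $\d D^2$. A \emph{drilled space} is an NPC space $X$ with a local isometry $Z\times S\times[0,1]\to X$ that maps $Z\times S\times[0,1)$ homeomorphically onto an open set. This open set is the \emph{end}, $Z$ is the \emph{core}, and $S$ is the \emph{normal circle}. It suffices to check the local isometry condition on the end, since short local geodesics in $X$ are minimizing. By the previous paragraph there is a splitting
\begin{equation}\label{eq:split}
X=U\cup_\phi(Z\times S\times[0,1]),\qquad \phi\colon Z\times S\times\{1\}\to U.
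\end{equation}
The \emph{filling} $\widehat X$ is the polyhedron obtained by attaching $Z\times D^2$ along $Z\times S\times\{0\}$. We write $X^\sharp$ for the double of $X$ along $Z\times S\times\{0\}$, so
\[
X^\sharp=U\cup_\phi(Z\times S\times[0,2])\cup_\phi U.
\]
A \emph{drilled subspace} is a subspace $A$ that meets the end in a set $Z_A\times S\times[0,1)$. If $A$ is convex, then $Z_A$ is convex in $Z$ and $A^\sharp$ is convex in $X^\sharp$, because convexity is a local condition.

We need one topological remark. Let $W$ be a manifold, and attach $\d W\times D^2$ to $W\times[0,4]$ by the quotient map $\d W\times[0,4]\to\d W\times S$. The result is a \emph{pinched collar}, that is, $W\times[0,4]$ with each interval over $\d W$ collapsed to a point. Indeed, over each collar line of $\d W$ both constructions turn a rectangle into a triangle.

\section{Building blocks}\label{sec:blocks}

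Let $a$ and $b$ be copies of $S$, and let $Q$ be the torus $a\times b$ with the open square $(0,1)\times(0,1)$ removed. It is NPC, with convex boundary of length $4$. Put $J=[\frac32,\frac72]\subset S$, so that $a\times J$ and $J\times b$ are flat annuli in $Q$. We build an NPC space $T$ from $Q\times[0,4]$ in three steps.
\begin{enumerate}
\item Attach $\d Q\times S\times[0,1]$, identifying $(x,t)\in\d Q\times[0,4]$ with $(x,t,1)$. This identifies the circles $\d Q\times\{0\}$ and $\d Q\times\{4\}$.
\item Attach to this circle the \emph{fin} $\d Q\times[0,1]$, along $\d Q\times\{1\}$.
\item Attach to the annulus $a\times J$ in $Q\times\{0\}$ the \emph{tab} $a\times J\times[0,1]$, along $a\times J\times\{1\}$.
\end{enumerate}
Steps (1) and (3) make $T$ a drilled space with core $\d Q\sqcup J$.

Let $Q'$ be the union of $Q\times\{4\}$ and the fin. Let $P$ be the union of the fin, the closure of the complement of $a\times J$ in $Q\times\{0\}$, and the two sides $a\times\d J\times[0,1]$ of the tab. Both $Q'$ and $P$ are convex in $T$; where the tab is attached, $T$ is locally the product of a line and a reflex corner. The surface $P$ is a pair of pants whose boundary circles have length $4$ and flat collars. It is a drilled subspace, and $\widehat P$ is a disk. The filling $\widehat T$ is obtained from $Q'$ by adding a pinched collar over $Q$ and then a $2$--handle along $a$.

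\begin{lem}\label{lem:B}
There is a drilled $4$--manifold $B$ whose core consists of eight tori, and which has one further boundary component, a convex product $\alpha\times\beta\times\nu$ of three copies of $S$. The filling $\widehat B$ is the exterior in $S^4$ of the standard torus $\alpha\times\beta\subset S^3\subset S^4$, framed by $S^3$ and with meridian $\nu$.
\end{lem}

Here ``standard'' includes the condition that $\alpha$ and $\beta$ bound disks on the two sides of the torus in $S^3$.

\begin{proof}
Attach $P\times[0,2]$ to $\d P\times S\times[0,1]$ along $\d P\times[0,2]\times\{1\}$, and call the resulting $3$--manifold $\Lambda$. One boundary component of $\Lambda$ is the genus two surface
\[
F=(P\times\{0,2\})\cup(\d P\times[2,4]\times\{1\}),
\]
which is convex because its corners are reflex. Put
\[
B=(P\times F)\cup_{\d P\times F}(\d P\times\Lambda).
\]
Write $\alpha_1,\alpha_2,\alpha_3$ and $\beta_1,\beta_2,\beta_3$ for the boundary circles of the first and the second copy of $P$, and write $\nu$ for the circle $S$ in $\Lambda$. Then $\d B$ consists of nine tori $\alpha_i\times\beta_j\times\nu$ with product collars. We regard the collars with $(i,j)\ne(3,3)$ as the end of $B$. For $(i,j)=(1,1),(1,2),(2,1),(2,2)$ we choose the normal circle to be $\alpha_1,\beta_2,\beta_1,\alpha_2$, respectively. For the other four we choose $\nu$. Put $\alpha=\alpha_3$ and $\beta=\beta_3$.

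Topologically, $B$ is the double of $P\times P$ with neighborhoods of the nine corner tori $\alpha_i\times\beta_j$ removed, and $\nu$ is their meridian. So filling $\widehat B$ along $\nu$ gives the double of a manifold $A$. This $A$ is obtained from $P\times P$ by attaching a copy of $S^1\times D^2\times[0,1]$ along a boundary neighborhood of each of the four tori $\alpha_i\times\beta_j$ with $i,j\le2$, so that the chosen normal circle bounds a disk.

We claim that $A$ is a ball. Give $P$ a handle decomposition with one $0$--handle and two $1$--handles $h_1,h_2$, where for $i\le2$ the $i$th boundary circle runs once over $h_i$ and misses the other $1$--handle. Then $P\times P$ has four $1$--handles and four $2$--handles $h_i\times h_j$. Each of the four attachments consists of a $2$--handle along the normal circle, followed by a $3$--handle along the sphere to which this $2$--handle compresses $\alpha_i\times\beta_j$. We take the attaching circle to be $\alpha_i\times\{x\}$ or $\{x\}\times\beta_j$ with $x$ in the $0$--handle.

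The sphere meets the belt circle of $h_i\times h_j$ once and misses those of the other $h_k\times h_l$. Hence the $3$--handles cancel the old $2$--handles. The four new $2$--handles run once over four different $1$--handles and cancel them. This proves the claim, and the double of $A$ is $S^4$.

It remains to locate $\alpha_3\times\beta_3$ in $\d A$. For $i\le2$ the face $\alpha_i\times P$ is Dehn filled once along a boundary circle of $P$ and once along $\alpha_i$, so it becomes a solid torus with meridian $\alpha_i$. These two solid tori turn $P\times\beta_3$ into a solid torus with meridian $\alpha_3$. In the same way, the other side of $\alpha_3\times\beta_3$ is a solid torus with meridian $\beta_3$.
\end{proof}

Let $\square=[2,3]\times[2,3]\subset J\times[0,4]$. Then $\square\times b$ is a solid torus in the flat region $J\times b\times[0,4]$ of $T$. Remove the interior of $S\times\square\times b$ from $S\times T$. The new boundary has reflex corners and so is convex. Glue $B$ to it by the isometry
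\[
\nu\to S,\qquad \beta\to\d\square,\qquad \alpha\to b.
\]
The result is a drilled space $G$, which contains $S\times P$ and $S\times Q'$ as convex subspaces. Its core consists of $S\times J$ and nine tori.

\begin{lem}\label{lem:ball}
The polyhedron $\widehat G\cup_{S\times Q'}(D^2\times Q')$ is a PL $4$--ball with boundary $(S\times\widehat P)\cup(D^2\times\d Q')$.
\end{lem}

\begin{proof}
Let $G_0$ be the same union with $S\times\widehat T$ in place of $\widehat G$. Up to a pinched collar, $G_0$ is $D^2\times Q'$ with $S\times D^2\times J$ attached along $S\times a\times J$. So it is a manifold with the stated boundary. The union of $D^2\times a\times J$ and $S\times D^2\times J$ is $S^3\times J$, and the rest of $G_0$ adds a $1$--handle joining its two boundary spheres. Thus $G_0$ is a punctured $S^1\times S^3$ whose fundamental group is generated by $b$. Surgery on $b$, with either framing, turns it into a ball. We show that inserting $\widehat B$ is such a surgery.

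The $3$--ball $D^3=(D^2\cup(S\times[1,4]))\times J$ contains $S\times\square$ as an unknotted solid torus with preferred longitude $S$, and $D^3\times b\subset G_0$. By Lemma~\ref{lem:B} and the decomposition $S^4=(D^3\times S^1)\cup(S^2\times D^2)$, we have
\[
\widehat B=\bigl((D^3\setminus\mathrm{Int}(\beta\times D^2))\times\alpha\bigr)\cup(S^2\times D^2),
\]
where $\beta\times D^2$ is unknotted with preferred longitude $\beta$ and meridian $\nu$. Our gluing identifies $\alpha$ with $b$, and it joins the two unknot exteriors by exchanging meridians and longitudes. The union of these exteriors is therefore a twice punctured $S^3$. So the total effect is to replace $D^3\times b$ by $S^2\times D^2$.
\end{proof}

\section{Main result}\label{sec:main}

Let $Y$ be a drilled space with core $Z$, split as in \eqref{eq:split}. Define
\[
C(Y)=(U\times P)\cup(Z\times G)\cup(Z\times S\times[0,1]\times Q').
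\]
Here $Z\times S\times P\subset Z\times G$ is attached to $U\times P$ by $\phi\times\mathrm{id}$, and then $Z\times S\times\{1\}\times Q'$ is attached to $Z\times S\times Q'\subset Z\times G$.

\begin{prop}\label{prop:C}
$C(Y)$ is a drilled space. Its core is the disjoint union of $Z\times Q'$, of $Y^\sharp$, and of nine products of $Z$ with a flat torus. It contains $Y\times S$ as a drilled subspace with a product collar, and there is a PL homeomorphism $\widehat{C(Y)}\to\widehat Y\times D^2$ that is the identity on $\widehat Y\times S$.
\end{prop}

\begin{proof}
Both attachments are splittings, so $C(Y)$ is NPC. The last piece gives the end over $Z\times Q'$. The tab and the end of $U\times P$ fit together to give the end over
\[
(U\times\d J)\cup(Z\times S\times J)=Y^\sharp.
\]
The other ends come from the nine tori in the core of $G$. Since $P\cap Q'$ is the fin, $C(Y)$ contains the product of $Y$ with the fin, and this is the required collar.

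The filling of $C(Y)$ is obtained from $U\times\widehat P$ by attaching the product of $Z$ with the ball of Lemma~\ref{lem:ball}. The space $\widehat Y\times\widehat P$ is obtained in the same way from the ball $D^2\times\widehat P$. The two balls have the same boundary, and the identity map of that boundary extends over them by coning.
\end{proof}

A \emph{drilling} of a finite simplicial complex $K$ is a drilled space $X$ with a PL homeomorphism $\widehat X\to K$, under which each subcomplex $L$ corresponds to the filling of a convex drilled subspace $X_L$. We write $Z_L$ for the core of $X_L$, and $K'$ for the barycentric subdivision of $K$.

\begin{thm}\label{thm:main}
For every finite simplicial complex $K$, the complex $K'$ has a drilling.
\end{thm}

\begin{proof}
Suppose that $\Delta^n$ has a drilling and that $\dim K\le n$. The folding map $K'\to\Delta^n$ sends the barycenter of each $k$--simplex to the $k$th vertex, and it is injective on every simplex. Pull back $X$, its metric and its end, one simplex at a time. This defines $X_L$ for every subcomplex $L\subset K'$.

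We show by induction on the number of simplices that $X_L$ is NPC and that $X_{L_0}$ is convex in it for each $L_0\subset L$. If $L_0\ne L$, choose a maximal simplex $\sigma$ of $L$ outside $L_0$. By induction $X_{\d\sigma}$ is convex in $X_{L\setminus\sigma}$, so
\[
X_L=X_{L\setminus\sigma}\cup_{X_{\d\sigma}}X_\sigma
\]
is a splitting, and both assertions follow. Thus $K'$ has a drilling.

It remains to drill $\Delta^n$. For $n\le1$ take the empty core. For $n\ge2$, induction and the previous paragraphs give a drilling of $(\d\Delta^n)'$. The transposition of two vertices of $\Delta^n$ preserves the folding map. So this drilling is the double $X_+\cup_YX_+$, where $X_+$ lies over a hemisphere and $Y$ lies over the equator. Put
\[
X=(X_+\times[0,4])\cup C(Y),
\]
attached by the local isometry $Y\times[0,4]\to Y\times S$.

Then $X$ is a drilled space, since the ends of the two parts match along $Y\times S$. By Proposition~\ref{prop:C}, $\widehat X$ is a pinched collar on the hemisphere $\widehat X_+$. It is thus a ball, with boundary $\widehat X_+\times\{0\}\cup\widehat X_+\times\{4\}=\d\Delta^n$. We identify it with $\Delta^n$ by coning.

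Finally we check that $X_+\cup_YX_+$ is convex in $X$. The double of $X$ along this subspace is obtained by attaching $X_+\times(\R/8\Z)$ to $C(Y)\cup_{Y\times\{0\}}C(Y)$. The attaching map is the product of the identity of $Y$ with a loop running around the figure eight $S\vee S$. It is a local isometry because $Y\times S$ has a product collar in $C(Y)$. So the double is NPC, and $X_+\cup_YX_+$ is the fixed set of its reflection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Apply Theorem~\ref{thm:main} to a PL triangulation of $M$. The core $Z$ is a closed PL manifold because $Z\times\mathrm{Int}\,D^2$ is open in $M$. The exterior is $X$, and its boundary $Z\times S$ has a product collar.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Fold one boundary circle of $S\times[0,1]$ onto a segment. This gives a disk $D_\pi$ with boundary $S$ and two cone points of angle $\pi$. Let $\Phi$ be its $k$--fold cyclic cover branched at these points with opposite monodromies. Then $\Phi$ has $k$ boundary circles and cone angles $k\pi\ge2\pi$, so it is NPC with convex boundary.

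Attach $k$ copies of $X$ to $Z\times\Phi$. The result $N$ is a closed NPC manifold with an isometric $\Z/k$--action whose quotient is $X\cup(Z\times D_\pi)=M$. The branch locus consists of two parallel copies of $Z$, and $N$ is connected because $Z\ne\emptyset$. The universal cover of a closed NPC PL $n$--manifold is homeomorphic to $\R^n$ (see Stone~\cite{Sto} and \cite{DJ}). Let $\Gamma$ be the group of all lifts of elements of $\Z/k$.
\end{proof}

The same proof shows that every compact polyhedron is PL homeomorphic to the quotient of an NPC space by an isometric involution.

\section{Manifolds with boundary}\label{sec:rel}

The coning argument of Davis, Januszkiewicz and Weinberger~\cite{DJW} now gives a relative version of Theorem~\ref{thm:link}.

\begin{thm}\label{thm:rel}
Every compact PL manifold $M$ of dimension at least $2$ contains a link whose exterior $R$ has incompressible boundary and the following property. If $W$ is an aspherical polyhedron containing $\d M$ as an incompressible subpolyhedron, then $R\cup_{\d M}W$ is aspherical. In particular, $R$ is aspherical if $\d M$ is.
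\end{thm}

\begin{proof}
Attach a cone to each component of $\d M$, and apply Theorem~\ref{thm:main} to a triangulation in which the cone points are vertices. Vertices are disjoint from $Z\times D^2$. Removing small cone neighborhoods of the cone points from $X$ therefore leaves the exterior $R$ of a link in a copy of $M$.

The boundary $Z\times S$ is incompressible in $X$, hence in $R$. In the $CAT(0)$ space $\widetilde X$, the complement of a lifted cone point retracts along geodesics onto a small sphere around that point. Hence $\d M$ is also incompressible in $R$.

Now cone off each component of the preimage of $\d M$ in $\widetilde R$. The resulting complex $R^*$ is simply connected and inherits a piecewise Euclidean metric with finitely many shapes. The link of each new cone point covers a $CAT(1)$ complex and so is $CAT(1)$. Thus $R^*$ is $CAT(0)$ by~\cite[II.5.4]{BH}, and in particular contractible.

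The universal cover of $R\cup W$ is a tree of copies of $\widetilde R$ and of universal covers of components of $W$. The latter are contractible. So it is homotopy equivalent to a tree of copies of $R^*$ joined at cone points, which is contractible.
\end{proof}

\begin{cor}
Let $L$ be an aspherical subpolyhedron of codimension at least $3$ in a closed PL manifold $M$. Then $M$ contains a link whose exterior is aspherical and contains $L$ incompressibly. In particular, if $\dim M\ge5$, then $M$ contains a link with aspherical exterior whose fundamental group has unsolvable word problem.
\end{cor}

\begin{proof}
A regular neighborhood $W$ of $L$ has incompressible boundary by general position. Apply Theorem~\ref{thm:rel} to $M\setminus\mathrm{Int}\,W$. For the last statement, embed in $M$ the finite aspherical $2$--complex with unsolvable word problem of Collins and Miller~\cite{CM}, which plays the same role in~\cite{Bel}.
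\end{proof}

\section{Decomposable manifolds}

To refill a link we need to know more about its components. For an NPC manifold $V$ with convex boundary, put
\[
DV=V\cup(\d V\times[0,2])\cup V.
\]
Let $Y$ be a closed NPC manifold with a splitting $Y=U\cup_\phi V$, where $V$ is a manifold of the same dimension and $H=\d V$. Put
\[
Y_V=U\cup_\phi(H\times[0,2])\cup_\phi U.
\]
This is a closed NPC manifold, since topologically it is the double of the complement of a shrunken copy of $V$. To \emph{excise} $V$ is to replace $Y$ by $DV\sqcup Y_V$.

A closed connected NPC manifold is \emph{elementary} if it is isometric to a product with a circle factor, or to a product of orientable surfaces. A point counts as the empty product. A closed NPC manifold is \emph{decomposable} if finitely many excisions, each applied to a union of components, make all its components elementary. A manifold $V$ with convex boundary is \emph{decomposable} if $DV$ is.

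\begin{lem}\label{lem:dec}\leavevmode
\begin{enumerate}
\item A product of closed decomposable manifolds is decomposable.
\item A closed manifold obtained from decomposable manifolds by identifying boundary components isometrically in pairs is decomposable.
\item Let an NPC manifold $W$ be the union of two codimension zero submanifolds $W_1,W_2$ that meet in a codimension zero submanifold $A_0$ of both boundaries. Let $A_i$ be the closure of $\d W_i\setminus A_0$. Assume that $\d W$ and all the $W_i$, $\d W_i$, $A_i$ are convex. If $W_1$, $W_2$ and $\d A_0$ are decomposable, then so is $W$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), excise in one factor at a time. For (2), let $V$ be the disjoint union of the pieces. Then $U$ is the gluing hypersurface, and $Y_V$ is its product with a circle.

For (3), excise from $DW$ the disjoint union $V$ of both copies of $W_1$ and both copies of $W_2$. Here $U=(\d W\times[0,2])\cup(A_0\times\{0,2\})$, and $DV$ is decomposable. Let $\Theta$ be the graph obtained from a square by doubling two opposite sides, embedded in $S^2$ with four faces. Then $(DW)_V$ is obtained from $\d A_0\times\Theta$ by attaching the products of $A_1,A_2,A_0,A_0$ with the four face boundaries. Excise these four products. Their doubles have circle factors. What remains is the product of $\d A_0$ with the double of a four-holed sphere, and (1) applies to it.
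\end{proof}

Let $\cA$ be the smallest class of triangulated PL manifolds that contains the empty complex and all simplices and is closed under the following operation. If $L_1,L_2\in\cA$ have the same dimension and meet in a codimension zero submanifold $L_0$ of both boundaries, possibly empty, with $\d L_0\in\cA$, then $L_1\cup L_2\in\cA$.

Shellable PL balls and spheres lie in $\cA$. This follows by induction on dimension, because at each step of a shelling $\d L_0$ is empty or a join of two boundaries of simplices.

\begin{lem}\label{lem:triang}
Every closed PL manifold has a triangulation $K$ with $K'\in\cA$.
\end{lem}

\begin{proof}
We prove by induction on dimension that there is a triangulation $K_0$ such that, for every subdivision of $K_0$, all sufficiently high iterated barycentric subdivisions lie in $\cA$.

Take a handle decomposition. The boundaries of the attaching regions are closed manifolds of lower dimension. Choose $K_0$ so that the handles are subcomplexes, and so that $K_0$ subdivides the triangulations of these closed manifolds given by induction. Adiprasito and Benedetti~\cite{AB} proved that all sufficiently high barycentric subdivisions of a triangulated PL ball are shellable. So after enough subdivisions all the handles and all the boundaries of attaching regions lie in $\cA$. Now attach the handles one at a time.
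\end{proof}

\begin{prop}\label{prop:dec}
Give $K'$ the drilling constructed in Theorem~\ref{thm:main}. If a subcomplex $L\subset K'$ lies in $\cA$, then $Z_L$ and $X_L^\sharp$ are decomposable.
\end{prop}

\begin{proof}
When $L$ is a manifold, $Z_L$ and $X_L^\sharp$ are manifolds with convex boundaries $Z_{\d L}$ and $X_{\d L}^\sharp$. By Lemma~\ref{lem:dec}(3), the proposition for $\dim K\le n$ follows once we know it for the faces of the drilled simplex $\Delta^n$. This is clear for $n\le1$, and we argue by induction on $n$.

The barycentric subdivisions of the proper faces of $\Delta^n$ are shellable. So is the equator, which is isomorphic to $(\d\Delta^{n-1})'$. It therefore remains to treat $X=(X_+\times[0,4])\cup C(Y)$, and we may assume that $Y^\sharp$ and the core $Z$ of $Y$ are decomposable. Let $Z_+$ be the core of $X_+$.

\emph{The core of $X$.} It consists of $Y^\sharp$, of products with circle factors, and of $(Z_+\times[0,4])\cup(Z\times Q')$. In the double of the last manifold, the two copies of $Z_+\times[0,4]$ and the collar form the product of $Z_+$ with a circle. Excising this product leaves the product of $Z$ with an orientable surface of genus $4$.

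\emph{The manifold $C(Y)^\sharp$.} Let $\Sigma$ be the orientable surface $D(P^\sharp)$. The definition of $C(Y)$ gives a splitting
\[
D(C(Y)^\sharp)=(U\times\Sigma)\cup(Z\times W).
\]
Here $W$ is a $4$--manifold with convex boundary $S\times\Sigma$, assembled from collars and four copies of $G\cup(S\times[0,1]\times Q')$. Excising $Z\times W$ gives $Y^\sharp\times\Sigma$ and $Z\times DW$. Outside the copies of $B$, the manifold $DW$ has the circle factor $S$. Each copy of $B$ is the union of $P\times F$ and $\d P\times\Lambda$. So $DW$ is decomposable by Lemma~\ref{lem:dec}(2), and hence $C(Y)^\sharp$ is decomposable.

\emph{The manifold $X^\sharp$.} Let $\Theta$ be the graph formed by two copies of $S$ joined by a segment of length $2$, embedded in $S^2$ with three faces. Then $D(X^\sharp)$ is obtained from $Y^\sharp\times\Theta$ by attaching three pieces along the face boundaries. Two of them are copies of $C(Y)^\sharp$, and the third is the product of $X_+^\sharp$ with a circle. All three are decomposable, and excising them leaves the product of $Y^\sharp$ with an orientable surface of genus $2$.
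\end{proof}

\section{Applications to homology}

We first realize excisions by satellite links.

\begin{lem}\label{lem:sat}
Let $Y=U\cup_\phi V$ be as in the definition of excision. Then $Y\times D^2$ contains a link
\[
Y_1=DV\sqcup Y_V\sqcup(H\times S)
\]
whose exterior is NPC, with convex boundary $(Y\sqcup Y_1)\times S$. The projection $Y_1\to Y$ is homotopic to the folding map, which is the given map on each copy of $U$ or $V$ and factors through $H$ on $H\times[0,2]$ and on $H\times S$.
\end{lem}

\begin{proof}
Attach to $T$ a second tab, along the annulus $J\times b$ in $Q\times\{4\}$, and call the result $T'$. Let $P'$ be obtained from $Q'$ by replacing this annulus with the two sides of the new tab. It is convex for the same reason as $P$. Form
\[
(U\times P)\cup(H\times T')\cup(V\times P'),
\]
attaching along $H\times P$ and $H\times P'$. As in Proposition~\ref{prop:C}, this is a drilled space containing $Y\times S$ with a product collar. Its core is $Y_1$.

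Attaching $2$--handles along $a$ and $b$ on opposite sides of $Q\times[0,4]$ gives $D^2\times[0,4]$. Hence $\widehat{T'}$ is a pinched collar between the disks $\widehat P$ and $\widehat{P'}$. Absorbing $H\times\widehat{T'}$ into $V\times\widehat{P'}$ along a collar of $H$ identifies the filling with $Y\times D^2$. This moves $Y$--coordinates only along collar lines, which gives the last statement.
\end{proof}

\begin{prop}\label{prop:simple}
The link $Z\subset M$ of Theorem~\ref{thm:link} can be chosen so that the boundary of the exterior is isometric to $Z\times S$ and each component $Y$ of $Z$ has one of two forms.
\begin{enumerate}
\item $Y=Y_0\times C$, where the circle $C$ is null-homotopic in $M$.
\item $Y=\Sigma_1\times\dots\times\Sigma_r$, where each $\Sigma_i$ is an orientable surface. It contains a flat annulus $c_i\times[0,2]$ and a loop $\delta_i$ that crosses the annulus once and is null-homotopic in $M$.
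\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:triang} and Proposition~\ref{prop:dec} we may start with a decomposable link. Inserting the exterior of Lemma~\ref{lem:sat} in place of $Y\times D^2$ keeps the exterior NPC with convex boundary. So we may assume that all components are elementary.

Let $Y$ be a product of surfaces. In the first factor, a shortest loop $c$ that is nonzero in mod $2$ homology is a simple nonseparating closed geodesic. Cut that factor open along $c$, multiply by the other factors to get $V$, and apply Lemma~\ref{lem:sat}. The first factor of $DV$ has the required annulus. For $\delta_1$ take the double of an arc joining the two copies of $c$; it folds to a null-homotopic loop. The other new components have circle factors. Repeating this in each factor gives a component of the form (2).

Finally, for each component $Y_0\times C$ with a circle factor, apply Lemma~\ref{lem:sat} with $V$ obtained by cutting $C$ at a point. Every new component is the product of $Y_0$ with a circle that folds to a null-homotopic loop.
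\end{proof}

We shall refill these components using fibers of torus knots. For distinct primes $p,q$, let $F_{pq}$ be the $pq$--fold cyclic cover of the disk $D_\pi$, branched at its two cone points with orders $p$ and $q$. This surface is NPC with connected convex boundary. Let $h$ be the deck transformation that rotates the boundary by $1/pq$ of a turn.

The quotient of $F_{pq}$ by any nontrivial group of deck transformations is a disk. So the eigenvalues of $h$ on $H_1(F_{pq})$ are primitive $pq$th roots of unity. The $pq$th cyclotomic polynomial takes the value $1$ at $1$, and therefore
\begin{equation}\label{eq:unit}
h^k-1\ \text{ is invertible on }H_1(F_{pq};\Z)\text{ whenever }\gcd(k,pq)=1.
\end{equation}

Let $E_0$ be the mapping torus of $h$ on $F_{35}$, with the local product metric. By \eqref{eq:unit} and the Wang sequence, both $E_0$ and its $6$--fold cyclic cover have the homology of a circle.

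The boundary of $E_0$ is the flat torus with lattice generated by $\lambda=(\ell,0)$ and $\mu=(\ell/35,s)$. Here $\lambda=\d F_{35}$, the class $\mu$ generates $H_1(E_0)$, and $s$ is the height of the mapping torus. Take $s=\ell\sqrt{34}/35$. Then $\gamma=\lambda-\mu$ is orthogonal to $\mu$. Thus $\d E_0$ is a metric product $\gamma\times\mu$ with $|\gamma|=\sqrt{34}\,|\mu|$, and $\gamma+\mu$ is null-homologous in $E_0$. We are free to rescale $E_0$.

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Take the link of Proposition~\ref{prop:simple}. For a map $g$, write $H_*(g;\cL)$ for the homology of its mapping cylinder relative to its source. For each component $Y$ we construct an NPC manifold $W$ with convex boundary $Y\times S$, and a map $g\colon W\to Y\times D^2$ that is the identity on the boundary, such that
\begin{equation}\label{eq:vanish}
H_j(g;\cL)=0\quad\text{for all }j\ne m+1\text{ and all local systems }\cL\text{ on }M.
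\end{equation}

Granting this, glue the manifolds $W$ to the exterior to get a closed NPC manifold $N$ and a map $f\colon N\to M$. By excision, $H_j(f;\cL)=0$ for $j\ne m+1$. So $f_*$ is injective in degree $m+1$ and bijective in degrees other than $m$ and $m+1$. In particular $N$ is connected. Since $2m>m+1$, taking $\cL$ to be the orientation system shows that $f$ preserves orientation characters and has degree $\pm1$. By Poincar\'e duality $f_*$ is then onto in all degrees, which proves the theorem.

\emph{Components of the form} (1). Scale $E_0$ so that $\mu=C$. Let $\Pi$ be an NPC pair of pants with convex boundary circles $S,\gamma_1,\gamma_2$, where $|\gamma_i|=|\gamma|$. Any three boundary lengths can be realized by attaching flat cylinders to a metric graph of rank two. Attach two copies of $E_0$ to $\Pi\times C$ by isometries that kill the classes $\gamma_1+C$ and $\gamma_2-C$.

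The resulting NPC manifold $E$ has boundary $C\times S$. It has the homology of a circle, generated by $C$, and $S$ is null-homologous in it. So the identity of the boundary extends to a homology equivalence $E\to C\times D^2$. Put $W=Y_0\times E$. As $\cL$ is trivial along $C$, the K\"unneth theorem gives $H_*(g;\cL)=0$.

\emph{Components of the form} (2). Here $r=m-1$. We want to use a flat $F_6$--bundle over $Y$. Its boundary is not a metric product, so we first construct a cobordism that creates the necessary holonomy.

Scale $E_0$ so that $|\mu|=2/3$, and regard $S$ as the $6$--fold cover of $\mu$. Let $Y_i$ be the product of $c_i$ with the other factors of $Y$, so that $Y_i\times[0,2]\subset Y$. Let $\theta_i\colon Y\to\mu$ wrap this interval $[0,2]$ once around $\mu$ and be zero elsewhere. Since $|\gamma|<4$, there is a square $\square_i$ of perimeter $|\gamma|$ in the interior of $[0,2]\times[2i-2,2i]$. In $Y\times[0,2r]\times\mu$, replace each $Y_i\times\square_i\times\mu$ by $Y_i\times E_0$. The result $W_0$ is NPC with convex boundary.

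Map $E_0$, by the identity on the boundary, to the solid torus with meridian $\gamma+\mu$. Using this solid torus in place of $E_0$ gives a principal circle bundle over $Y\times[0,2r]$, with relative Euler number $\pm1$ over each $\square_i$. Extend its trivialization from $Y\times\{0\}$. We obtain a map $W_0\to Y\times[0,2r]\times\mu$ that is the identity at the bottom, and at the top is
\[
(y,z)\mapsto(y,z+\theta(y)),\qquad \theta=\textstyle\sum\pm\theta_i.
\]

Pull back the cover $S\to\mu$ to get $g_1\colon W_1\to Y\times[0,2r]\times S$. This is a homeomorphism outside the modified regions. Over the $i$th region it is a map of bundles over $Y_i$. On each fiber it is the homology equivalence from the $6$--fold cover of $E_0$ to a solid torus, and this solid torus projects to an arc in $Y$. Hence $g_1$ is a homology equivalence for all local coefficients pulled back from $Y$.

The bottom of $W_1$ is $Y\times S$. The top is a flat circle bundle over $Y$ whose holonomy consists of rotations by multiples of $1/6$ of a turn, and is $\pm1/6$ of a turn along each $\delta_i$. Scale $F_6$ to have boundary length $4$, and attach the associated flat $F_6$--bundle to the top of $W_1$. This is our NPC manifold $W$. On the top of $W_1$ the map $g_1$ is a fiber-preserving homeomorphism onto $Y\times S$, so it extends to a fiber-preserving map from the $F_6$--bundle to $Y\times D^2$. This defines $g$, and the Serre spectral sequence gives
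\[
H_j(g;\cL)\cong H_{j-2}(Y;\mathcal M),\qquad \mathcal M=\cL\otimes H_1(F_6).
\]

Each $\delta_i$ acts trivially on $\cL$ and by $h^{\pm1}$ on $H_1(F_6)$. So $\delta_i-1$ is invertible on $\mathcal M$ by \eqref{eq:unit}. The coinvariants $H_0(\Sigma_1;\mathcal M)$ and the invariants $H_2(\Sigma_1;\mathcal M)$ therefore vanish, and
\[
H_j(Y;\mathcal M)\cong H_{j-1}(\Sigma_2\times\dots\times\Sigma_r;H_1(\Sigma_1;\mathcal M)).
\]
For $i\ge2$ the element $\delta_i-1$ is still invertible on the new coefficients, because it is an automorphism of the $\pi_1(\Sigma_1)$--module $\mathcal M$. By induction $H_j(Y;\mathcal M)=0$ for $j\ne r$. Since $r+2=m+1$, this is \eqref{eq:vanish}.
\end{proof}

\begin{cor}
If $M$ is orientable, then $N$ in Theorem~\ref{thm:homology} can be chosen to have nonzero simplicial volume.
\end{cor}

\begin{proof}
There are smooth homology $n$--spheres $\Sigma$ with nonzero simplicial volume. For $n\ge5$ see Nabutovsky and Weinberger~\cite{NW,Wei}. For $n=4$ see Fujiwara and Manning~\cite{FM}, who answered a question in~\cite{Bel}. Apply the theorem to $M\#\Sigma$. The pinch map $M\#\Sigma\to M$ is a homology equivalence for all local coefficients, and $N$ maps onto $\Sigma$ with degree one.
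\end{proof}

\section{Questions}

\begin{quest}
Does every closed PL manifold contain a link with aspherical exterior whose fundamental group is hyperbolic relative to the boundary subgroups? Can $N$ in Corollary~\ref{cor:cover} be locally $CAT(-1)$? Strict hyperbolization~\cite{CD} does not help directly, since it changes the topology of each cube.
\end{quest}

\begin{quest}
For connected $M$ of dimension at least $4$, can the link in Theorem~\ref{thm:link} be chosen connected?
\end{quest}

\begin{quest}
Does every closed topological manifold, triangulable or not, contain a locally flat submanifold of codimension two with aspherical complement?
\end{quest}

\end{document}
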